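\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}
\usepackage{geometry}
\numberwithin{equation}{section}

\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\LL{\mathbb L}
\def\GG{\mathbb G}
\def\Zf{\mathbb Z_{(5)}}
\def\wt{\widetilde}
\def\rk{\operatorname{rk}}
\def\Tr{\operatorname{Tr}}
\def\SL{\operatorname{SL}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title{Failure of the derived Torelli theorem for Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct deformation equivalent Calabi--Yau threefolds which have the same polarized integral Hodge structure but are not derived equivalent. This answers a question of Ottem and Rennemo. The threefolds are simply connected, have torsion-free cohomology and have isomorphic rational Chow motives. They are neither birational nor $\LL$-equivalent. Such examples occur at the very general point of two complete families, one of which has maximally unipotent monodromy, and also over number fields. They are distinguished by the coniveau filtration modulo five.
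\end{abstract}

\maketitle

\section{Introduction}

The Torelli problem for Calabi--Yau threefolds has been weakened twice in response to counterexamples. Szendr\H oi \cite{Sze00} found deformation equivalent threefolds with the same polarized Hodge structure on $H^3(-,\ZZ)$ which are birational but not isomorphic. Ottem and Rennemo \cite{OR} and Borisov, C\u ald\u araru and Perry \cite{BCP} then found such pairs which are not even birational. In both cases the two threefolds are derived equivalent. Conversely, a derived equivalence of Calabi--Yau threefolds always induces a Hodge isometry on $H^3(-,\ZZ)$ modulo torsion, by an argument of Addington \cite[Proposition 2.1]{OR}.

For K3 surfaces, Hodge theory does determine the derived category \cite{Orl}. Kapustka and Rampazzo \cite{KR} used this to study Calabi--Yau pairs arising from roofs of projective bundles. They construct a Hodge isometry between the two members of a pair, deduce a derived equivalence in dimension two, and conjecture one in general. In the threefold pairs of \cite{KR19} and \cite{KRS}, Hodge equivalence, derived equivalence and $\LL$-equivalence all hold together. One would like to know whether the Hodge isometry is by itself the reason. Ottem and Rennemo \cite[Section 1.2]{OR} asked whether deformation equivalent Calabi--Yau threefolds with isometric integral Hodge structures must be derived equivalent. As a possible counterexample they pointed to the threefolds of Aspinwall and Morrison \cite{AM}, which share their rational Hodge structure \cite{Sze04}. Addington and Tighe \cite{AT} showed that the integral Hodge structures of those threefolds differ, so they do not decide the question.

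Here we show that the answer is negative, even generically (Theorem \ref{main}). We construct two locally complete families of simply connected Calabi--Yau threefolds with torsion-free cohomology, with Hodge numbers $(h^{1,1},h^{2,1})=(13,1)$ and $(8,2)$. A very general member of either family is one of six members which have the same polarized integral Hodge structure and the same rational Chow motive. No two of the six are derived equivalent, birational or $\LL$-equivalent.

The threefolds are crepant resolutions of quotients of the product of a K3 surface and an elliptic curve by a dihedral group of order ten. This is a variant of the construction of Borcea and Voisin \cite{Bor,Voi}; free dihedral actions on such products appear in \cite{OS}. The rotations act on the elliptic curve by translations, so the threefold depends on a level five structure. For suitable K3 surfaces the Hodge structure forgets this level structure. The derived category remembers it, through the subgroup of classes in $H^3(-,\ZZ/5)$ which vanish on a Zariski open set. To bound this subgroup we use a specialization argument of Gabber \cite{Gab} and, over number fields, a theorem of Bloch and Esnault \cite{BE}. These tools were applied to the integral Hodge conjecture in \cite{CT} and \cite{Dia}.

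In Section \ref{construction} we state the main theorem and construct the threefolds. Their Hodge structures are compared in Section \ref{hodge}. In Section \ref{coniveau} we extract from the coniveau filtration an invariant of both derived equivalence and $\LL$-equivalence, and we compute it. In Section \ref{families} we produce the two K3 families to which the construction applies: one surface comes from the quintic del Pezzo surface, and the others from the root system $H_4$.

\section{Dihedral K3 surfaces and Calabi--Yau threefolds}\label{construction}

Varieties are complex unless another field is named, and derived equivalences are exact and $\CC$-linear. A Calabi--Yau threefold is a smooth projective threefold $X$ with trivial canonical bundle and $h^{1,0}=h^{2,0}=0$. Two varieties are $\LL$-equivalent if the difference of their classes in the Grothendieck ring is annihilated by a power of $\LL=[\mathbb A^1]$. We write $\Zf$ for the localization of $\ZZ$ at $5$. For a lattice $T$, we write $T(a)$ for the same group with the form multiplied by $a$.

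\begin{question}[{\cite[Section 1.2]{OR}}]\label{question}
Let $X$ and $X'$ be deformation equivalent Calabi--Yau threefolds such that $H^3(X,\ZZ)\simeq H^3(X',\ZZ)$ as polarized Hodge structures. Are $X$ and $X'$ derived equivalent?
\end{question}

\begin{theorem}\label{main}
There are two locally complete families of Calabi--Yau threefolds over connected bases, with $(h^{1,1},h^{2,1})=(13,1)$ and $(8,2)$, whose members are simply connected and have torsion-free integral cohomology. For a very general member $X_1$ of either family there are members $X_2,\dots,X_6$ of the same family such that:
\begin{enumerate}
\item the polarized Hodge structures $H^3(X_i,\ZZ)$ are all isomorphic, and so are the rational Chow motives of the $X_i$;
\item for $i\neq j$, the threefolds $X_i$ and $X_j$ are not derived equivalent, not birational and not $\LL$-equivalent.
\end{enumerate}
The first family contains a pair satisfying (1) and (2) which is defined over a number field. The second family has a boundary point of maximally unipotent monodromy.
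\end{theorem}

\subsection{The construction}

\begin{definition}
A dihedral K3 surface is a projective K3 surface $S$ with a symplectic automorphism $g$ of order five and an anti-symplectic involution $\iota$ such that:
\begin{enumerate}
\item $\iota g\iota=g^{-1}$;
\item the fixed locus of $\iota$ consists of $m\geq1$ disjoint smooth rational curves.
\end{enumerate}
We set $D=\langle g,\iota\rangle$ and $T=\{x\in H^2(S,\ZZ)\mid gx=x,\ \iota x=-x\}$.
\end{definition}

The space $T\otimes\CC$ contains $H^{2,0}(S)$, so $T^\perp$ consists of divisor classes. The automorphism $g$ has four fixed points \cite{Nik79}. By the Lefschetz formula its trace on $H^2(S)$ is $2$, and hence $H^2(S,\ZZ)^g$ has rank six.

\begin{lemma}\label{cyclic}
Let $\mu$ be $\langle g\rangle$ or $\langle\iota\rangle$. Then $H^1(\mu,H^2(S,\ZZ))=0$, and every invariant class in $H^2(S,\ZZ)$ lifts to the equivariant cohomology group $H^2_\mu(S,\ZZ)$.
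\end{lemma}
\begin{proof}
The spectral sequence $H^a(\mu,H^b(S,\ZZ))\Rightarrow H^{a+b}_\mu(S,\ZZ)$ is concentrated in the rows $b=0,2,4$. Restriction to a fixed point shows that no differential enters the bottom row. The equivariant class of a fixed point lifts the generator of $H^4(S,\ZZ)$, so no differential leaves the top row. Thus the spectral sequence degenerates, which gives the second claim.

For odd $k>4$ we have $H^k_\mu(S,\ZZ)=H^k_\mu(S^\mu,\ZZ)=0$, because $S^\mu$ is a union of points or of rational curves. Hence $H^{k-2}(\mu,H^2(S,\ZZ))=0$, and the first claim follows by periodicity.
\end{proof}

Let $E$ be an elliptic curve and $e\in E$ a point of order five. Put $F=E/\langle e\rangle$ and let $\chi\in H^1(F,\ZZ/5)$ be the class of the torsor $E\to F$. The pairs $(E,e)$ and $(F,\chi)$ determine each other. The group $D$ acts on $S\times E$ by
\[
g(s,x)=(gs,\,x+e),\qquad \iota(s,x)=(\iota s,\,-x),
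\]
and preserves the holomorphic three-form. Since $g$ acts freely, we get a smooth quotient and a fibre bundle with fibre $S$:
\[
S\times E\xrightarrow{\ q\ }M:=(S\times E)/\langle g\rangle\xrightarrow{\ f\ }F.
\]
The involution $\iota$ descends to $M$ and covers $-1$ on $F$. As $E[2]\to F[2]$ is bijective, its fixed locus $Z\subset M$ consists of $4m$ disjoint smooth rational curves. We define
\[
X=(\operatorname{Bl}_ZM)/\iota .
\]
Near $Z$ this is the product of a curve with the minimal resolution of $\CC^2/\pm1$. So $X$ is smooth and projective with trivial canonical bundle. For fixed $S$, these threefolds form a smooth projective family over the modular curve $Y_1(5)$, which is connected.

The curves we blow up are rational, so
\begin{equation}\label{invariants}
H^3(X,A)=H^3(M,A)^\iota\quad\text{for } A=\QQ,\ \Zf,\ \ZZ/5 .
\end{equation}
In particular
\begin{equation}\label{rational}
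H^3(X,\QQ)=H^3(S\times E,\QQ)^D=T\otimes H^1(E,\QQ)=T\otimes H^1(F,\QQ).
\end{equation}
The intersection form of $X$ is $1/10$ of that of $S\times E$, or equivalently $1/2$ of that of $S\times F$.

\subsection{Topology of the threefolds}

\begin{proposition}\label{topology}
The variety $X$ is a simply connected Calabi--Yau threefold with
\[
h^{1,1}(X)=7-\rk T+4m,\qquad h^{2,1}(X)=\rk T-1 .
\]
The groups $H^*(X,\ZZ)$ and $H^3(M,\ZZ)$ are torsion-free.
\end{proposition}
\begin{proof}
The general fibre of $X\to F/\pm1=\PP^1$ is $S$. Each of the four special fibres has a component of multiplicity one, namely any exceptional divisor in it. Hence $\pi_1(S)\to\pi_1(X)\to\pi_1(\PP^1)$ is exact \cite[Lemma 1.5]{Nor}, and $X$ is simply connected. The space $H^2(X,\QQ)$ is the sum of $H^2(S,\QQ)^D$, $H^2(E,\QQ)$ and the span of the $4m$ exceptional divisors. Together with Equation \ref{rational}, this gives $h^{2,0}=0$ and the stated Hodge numbers.

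Write $H=H^2(S,\ZZ)$. The Leray spectral sequence gives $H^3(M,\ZZ)=H^1(F,R^2f_*\ZZ)$. We can choose a basis of $\pi_1(F)$ whose elements act on $H$ as the identity and as $g$. Therefore
\[
H^3(M,\ZZ)\simeq H^g\oplus H/(g-1)H .
\]
The torsion subgroup is $H^1(\langle g\rangle,H)$, which vanishes by Lemma \ref{cyclic}.

By Poincar\'e duality and simple connectedness, it remains to show that $H^3(X,\ZZ)$ is torsion-free. The exceptional divisors have no first cohomology, so $H^3(X,\ZZ)$ injects into
\[
H^3\big((M\setminus Z)/\iota,\ZZ\big)=H^3_{\langle\iota\rangle}(M\setminus Z,\ZZ).
\]
Since $Z$ has codimension two, the Gysin sequence shows that this group has the same torsion as $H^3_{\langle\iota\rangle}(M,\ZZ)=H^3_D(S\times E,\ZZ)$. By transfer, the odd torsion of the latter injects into $H^3(M,\ZZ)$, and the $2$-primary torsion injects into $H^3_{\langle\iota\rangle}(S\times E,\ZZ)$. Now
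\[
H^3(\langle\iota\rangle,\ZZ)=0,\qquad H^2(\langle\iota\rangle,H^1(E,\ZZ))=0,\qquad H^1(\langle\iota\rangle,H^2(S\times E,\ZZ))=0,
\]
the last by Lemma \ref{cyclic}. So $H^3_{\langle\iota\rangle}(S\times E,\ZZ)$ injects into the free group $H^3(S\times E,\ZZ)$.
\end{proof}

\section{Hodge structures}\label{hodge}

In general the lattice $H^3(X,\ZZ)$ depends on the level structure. We single out two situations in which it does not.

\begin{definition}\label{kinds}
A dihedral K3 surface is of the first kind if $T\otimes\Zf$ is unimodular, and of the second kind if $T(1/5)\otimes\Zf$ is unimodular.
\begin{enumerate}
\item For the first kind we put $C=F$ and $\lambda=\chi$.
\item For the second kind we put $C=E$, and we let $\lambda\in H^1(E,\ZZ/5)$ be the Poincar\'e dual of $e\in E[5]=H_1(E,\ZZ/5)$.
\end{enumerate}
In both cases we write $X=X(C,\lambda)$.
\end{definition}

Thus $X(C,\lambda)$ is defined for every elliptic curve $C$ and every nonzero $\lambda\in H^1(C,\ZZ/5)$, and $Y_1(5)$ is the moduli space of these pairs. For the second kind, $\lambda$ spans the annihilator of $e$, which is the image of $H^1(F,\ZZ/5)\to H^1(E,\ZZ/5)$.

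\subsection{The middle cohomology}

For $t\in T$, choose a lift to $H^2_{\langle g\rangle}(S,\ZZ)$ by Lemma \ref{cyclic}. We denote by $\wt t$ both this lift and its pullback to $H^2_{\langle g\rangle}(S\times E,\ZZ)=H^2(M,\ZZ)$. For $a\in H^1(F,\ZZ)$ we have
\begin{equation}\label{lift}
q^*(\wt t\cup f^*a)=t\otimes a .
\end{equation}

\begin{proposition}\label{isometry}
Let $S$ be of the first or second kind. Under the identification of Equation \ref{rational},
\[
H^3(X(C,\lambda),\Zf)=T\otimes H^1(C,\Zf),
\]
and the lattice $H^3(X(C,\lambda),\ZZ)\subset T\otimes H^1(C,\QQ)$ does not depend on $\lambda$. In particular, for fixed $C$ all the $X(C,\lambda)$ have the same polarized integral Hodge structure.
\end{proposition}
\begin{proof}
The map $q^*$ is injective on $H^3(M,\ZZ)$ by Proposition \ref{topology}. So the class $\wt t\cup f^*a$ is $\iota$-invariant, and Equations \ref{invariants} and \ref{lift} give
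\[
T\otimes H^1(F,\Zf)\ \subset\ H^3(X,\Zf)\ \subset\ T\otimes H^1(E,\Zf).
\]
The middle lattice is unimodular for the intersection form of $X$. For the same form, the left lattice is unimodular if $S$ is of the first kind, and the right lattice is unimodular if $S$ is of the second kind. This proves the first claim.

Let $\Lambda_\lambda\subset T\otimes H^1(C,\QQ)$ be the lattice $H^3(X(C,\lambda),\ZZ)$. These lattices form a local system on $Y_1(5)$. Hence $\Lambda_\lambda$ is preserved by $1\otimes\gamma$ for all $\gamma$ in the stabilizer of $\lambda$ in $\SL(H^1(C,\ZZ))$. This stabilizer is dense in $\SL_2(\ZZ_p)$ for every prime $p\neq5$, so $\Lambda_\lambda\otimes\ZZ_p$ is preserved by the whole group $\SL(H^1(C,\ZZ))$. At $p=5$ the same holds by the first claim. Therefore $\Lambda_\lambda$ is preserved by $\SL(H^1(C,\ZZ))$.

A path in $Y_1(5)$ from $(C,\lambda)$ to $(C,\lambda')$ gives an element $\gamma$ of this group with $\Lambda_{\lambda'}=(1\otimes\gamma)\Lambda_\lambda$. So $\Lambda_{\lambda'}=\Lambda_\lambda$. The Hodge decomposition and the form on $T\otimes H^1(C,\QQ)$ do not involve $\lambda$.
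\end{proof}

\subsection{Chow motives}

\begin{lemma}\label{motives}
For fixed $S$, the rational Chow motive of $X$ depends only on the isogeny class of $E$.
\end{lemma}
\begin{proof}
The motive $h(X)$ is the sum of $h(S\times E)^D$ and $4m$ copies of $\LL\oplus\LL^2$. The graph of a translation by a torsion point differs from the diagonal by a torsion class in $\operatorname{Pic}(E\times E)$, so it acts as the identity on $h(E)$. Hence $h(S\times E)^D=(h(S)^g\otimes h(E))^\iota$. An isogeny induces an isomorphism of rational motives which commutes with $-1$.
\end{proof}

\section{Coniveau and derived equivalence}\label{coniveau}

For a smooth variety $Y$, let $N^cH^i(Y,\ZZ/5)$ be the group of classes which vanish outside a closed algebraic subset of codimension at least $c$. Thus $N^1H^i(Y,\ZZ/5)$ is the kernel of the map to the Galois cohomology group $H^i(\CC(Y),\ZZ/5)$. The group $N^1H^2(Y,\ZZ/5)$ is spanned by divisor classes. We identify $\ZZ/5$ with $\mu_5$.

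\subsection{An invariant of derived equivalence and \texorpdfstring{$\LL$}{L}-equivalence}

\begin{lemma}\label{correspondences}
Let $Y$ and $Y'$ be smooth, projective and connected. A cycle $z$ of codimension $\dim Y+r$ on $Y\times Y'$ maps $N^cH^i(Y,\ZZ/5)$ to $N^{c+r}H^{i+2r}(Y',\ZZ/5)$.
\end{lemma}
\begin{proof}
Let $\alpha$ be supported on $B\subset Y$ of codimension at least $c$. By the moving lemma we may assume that $z$ meets $B\times Y'$ properly. Then $z_*\alpha$ is supported on the image of $|z|\cap(B\times Y')$ in $Y'$, which has codimension at least $c+r$.
\end{proof}

The last step of the next proof follows Efimov's use of additive Hodge-theoretic invariants \cite{Efi}.

\begin{proposition}\label{criterion}
Let $X$ and $X'$ be simply connected Calabi--Yau threefolds with torsion-free cohomology. Suppose that $H^3(X,\Zf)$ and $H^3(X',\Zf)$ are both identified with a Hodge structure $V$. Let $W\subset V/5V$ be a subspace preserved by all Hodge endomorphisms of $V$. If
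\[
W\subset N^1H^3(X,\ZZ/5)\qquad\text{and}\qquad W\not\subset N^1H^3(X',\ZZ/5),
\]
then $X$ and $X'$ are not derived equivalent, not birational and not $\LL$-equivalent.
\end{proposition}
\begin{proof}
For a smooth projective variety $Y$ and $k\in\ZZ$, let $A_k(Y)$ be the finitely generated $\Zf$-module of linear maps $V\to H^{2k+3}(Y,\Zf)$ which are rationally morphisms of Hodge structures of type $(k,k)$. Each element of $A_k(Y)/5$ induces a map $V/5V\to H^{2k+3}(Y,\ZZ/5)$. Put
\[
\nu(Y)=\sum_k\dim_{\ZZ/5}\big\{\phi\in A_k(Y)/5\ \big|\ \phi(W)\subset N^{k+1}H^{2k+3}(Y,\ZZ/5)\big\}.
\]
For $X$ and $X'$ only $k=0$ contributes, and $A_0$ is the ring of Hodge endomorphisms of $V$. For $X$ every $\phi$ satisfies the condition, while for $X'$ the identity does not. Hence $\nu(X)>\nu(X')$.

Suppose that $X$ and $X'$ are derived equivalent, and let $\mathcal P$ be a Fourier--Mukai kernel of the equivalence \cite{Orl}. Its Mukai vector induces an isomorphism of rational cohomology groups which preserves parity. The inverse is induced by the kernel of the inverse functor \cite[Chapter 5]{Huy06}. The odd cohomology of both threefolds is $H^3$, on which only the codimension three part of the Mukai vector acts. This part is
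\[
\operatorname{ch}_3(\mathcal P)+\tfrac1{24}\,c_1(\mathcal P)\big(c_2(X)+c_2(X')\big),
\]
an algebraic class with denominators dividing $24$. So we obtain an isomorphism $H^3(X,\Zf)\simeq H^3(X',\Zf)$ which, like its inverse, is induced by a cycle with coefficients in $\Zf$. By Lemma \ref{correspondences} we get $\nu(X)=\nu(X')$, a contradiction. Birational Calabi--Yau threefolds are derived equivalent \cite{Bri}, so $X$ and $X'$ are not birational either.

In the standard decompositions of the cohomology of a projective bundle and of a blowup, all inclusions and projections are induced by algebraic cycles. By Lemma \ref{correspondences}, a $\PP^{c-1}$-bundle over a smooth projective $B$ therefore has invariant $c\,\nu(B)$. Likewise $\nu(\operatorname{Bl}_BY)=\nu(Y)+(c-1)\nu(B)$ if $B\subset Y$ is smooth of codimension $c$. By Bittner's presentation of the Grothendieck ring \cite{Bit}, $\nu$ extends to a group homomorphism $K_0(\operatorname{Var}_\CC)\to\ZZ$. Since $\nu(Y\times\PP^1)=2\nu(Y)$, we have $\nu(\LL x)=\nu(x)$ for all $x$. So $X$ and $X'$ are not $\LL$-equivalent.
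\end{proof}

\subsection{Classes vanishing at the generic point}

Let $S$ be of the first or second kind and $X=X(C,\lambda)$. By Propositions \ref{topology} and \ref{isometry},
\[
H^3(X,\ZZ/5)=T\otimes H^1(C,\ZZ/5).
\]
The extension $\CC(M)/\CC(X)$ has degree two. Hence a class in this group lies in $N^1$ on $X$ if and only if it lies in $N^1$ on $M$.

\begin{proposition}\label{lower}
We have $T\otimes\lambda\subset N^1H^3(X(C,\lambda),\ZZ/5)$.
\end{proposition}
\begin{proof}
Choose a nonempty $g$-invariant affine open set $U\subset S$ on which $g$ acts freely. The open set $M_U=(U\times E)/\langle g\rangle$ of $M$ maps to the affine surface $U/\langle g\rangle$. Let $u\in H^1(U/\langle g\rangle,\ZZ/5)$ be the class of the cover $U$. On $M_U$, both $f^*\chi$ and the pullback of $u$ are the class of the cover $U\times E$, so they agree. For $t\in T$, the class $\wt t$ is also pulled back from $U/\langle g\rangle$.

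If $S$ is of the first kind, the class $t\otimes\lambda$ is $\wt t\cup f^*\chi$. On $M_U$ it is the pullback of $\wt t\cup u$. This lies in $H^3(U/\langle g\rangle,\ZZ/5)$, which is zero because the surface is affine.

If $S$ is of the second kind, $T\otimes\lambda$ is spanned by the classes $\wt t\cup f^*a$ with $t\in T$ and $a\in H^1(F,\ZZ/5)$. The element $t/5$ lies in the dual of $T\otimes\Zf$. Since $H^2(S,\ZZ)$ is unimodular, $t/5$ is the orthogonal projection of some $y\in H^2(S,\Zf)$. Then $t-5y\in T^\perp\otimes\Zf$, so $t$ is a divisor class modulo $5$.

Thus the image of $\wt t$ in $H^2(K,\ZZ/5)$, where $K=\CC(S)^g$, is split by the cyclic extension $\CC(S)/K$. It is therefore of the form $(h)\cup u$ for some $h\in K^*$. In $H^3(\CC(M),\ZZ/5)$ we obtain
\[
\wt t\cup f^*a=(h)\cup f^*(\chi\cup a)=0,
\]
because $H^2(\CC(F),\ZZ/5)=0$.
\end{proof}

\subsection{Classes surviving at the generic point}

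The following is a form of Gabber's result \cite{Gab}; see also \cite{CT}. We include the proof since we need it for every nonzero $\beta$.

\begin{lemma}\label{gabber}
Let $Y$ be a smooth connected variety defined over an algebraically closed subfield $k\subset\CC$, and let $\alpha\in H^2(Y,\ZZ/5)$ be a class not in $N^1$. Let $A$ be an elliptic curve with $j(A)\notin k$, and let $\beta\in H^1(A,\ZZ/5)$ be nonzero. Then $\alpha\otimes\beta\notin N^1H^3(Y\times A,\ZZ/5)$.
\end{lemma}
\begin{proof}
We regard $\alpha$ as an \'etale class on $Y_k$. Vanishing of a class at the generic point is unaffected by an extension of algebraically closed ground fields. The pairs $(A,\beta)$ with $j(A)\notin k$ are the geometric generic points of the irreducible curve $Y_1(5)_k$. So it suffices to treat one such pair, over any algebraically closed extension of $k$.

Take the union of the fields $K_n=k((\tau^{1/n}))$ with $5\mid n$, and the Tate curve $A=\GG_m/\tau^\ZZ$. Let $\beta$ be the class of the cover $\GG_m/(\tau^{1/5})^\ZZ\to A$ given by $z\mapsto z^5$. The identity component $\GG_m$ of the special fibre of the N\'eron model defines a discrete valuation on $K_n(Y\times A)$ with residue field $k(Y)(z)$. The classes $\alpha$ and $\beta$ are unramified at this valuation, and they specialize to $\alpha$ and to the Kummer class $(z)$.

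The class $\alpha\cup(z)$ is nonzero in $H^3(k(Y)(z),\ZZ/5)$, since its residue at $z=0$ is $\pm\alpha$. The cohomology of the residue field injects into that of the completion. Hence $\alpha\cup\beta$ is nonzero over $K_n(Y\times A)$ for every $n$, and so it is nonzero over the union.
\end{proof}

\begin{proposition}\label{upper}
Assume that $T$ is the transcendental lattice of $S$, and that $j(C)$ is transcendental over a field of definition of $(S,g,\iota)$. Then
\[
N^1H^3(X(C,\lambda),\ZZ/5)\neq H^3(X(C,\lambda),\ZZ/5).
\]
\end{proposition}
\begin{proof}
The curves $E$ and $F$ are isogenous, so both $j$-invariants are transcendental over that field.

Let $S$ be of the first kind. Choose $t\in T$ with $t^2$ prime to $5$. As $t$ is orthogonal to all divisors, it does not lie in $N^1H^2(S,\ZZ/5)$. Choose $a\in H^1(F,\ZZ/5)$ which is not a multiple of $\chi$, so that its pullback to $E$ is nonzero. By Lemma \ref{gabber}, the pullback of $\wt t\cup f^*a$ to $S\times E$ is not in $N^1$. So $\wt t\cup f^*a$ is not in $N^1$.

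Let $S$ be of the second kind. Choose $t\in T$ with $t^2/5$ prime to $5$, and $y\in H^2(S,\Zf)$ whose orthogonal projection to $T\otimes\QQ$ is $t/5$. Replacing $y$ by $(y-\iota y)/2$, we may assume that $\iota y=-y$. Then $\sum_ig^iy$ lies in $T\otimes\QQ$, and hence it equals $t$.

Let $\overline S$ be the minimal resolution of $S/\langle g\rangle$. Let $w\in H^2(\overline S,\Zf)$ be the pullback of the transfer of $y$ to $S/\langle g\rangle$. This transfer pulls back to $t$ on $S$. So $w$ is orthogonal to all curves on $\overline S$, and $w^2=t^2/5$ is a unit. Therefore $w\notin N^1H^2(\overline S,\ZZ/5)$.

The transfer $H^1(E,\ZZ/5)\to H^1(F,\ZZ/5)$ has rank one. Choose $b$ whose transfer $b'$ is nonzero. The class $q_*(y\otimes b)\in H^3(M,\ZZ/5)$ is $\iota$-invariant, so it belongs to $H^3(X,\ZZ/5)$. Its corestriction from $\CC(M)$ to $\CC(\overline S\times F)$ is $w\otimes b'$, which is nonzero by Lemma \ref{gabber}. So $q_*(y\otimes b)$ is not in $N^1$.
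\end{proof}

\begin{theorem}\label{general}
Let $S$ be a dihedral K3 surface of the first or second kind whose transcendental lattice is $T$. Let $C$ be an elliptic curve such that:
\begin{enumerate}
\item[(a)] every Hodge endomorphism of $T\otimes H^1(C,\QQ)$ has the form $u\otimes1$;
\item[(b)] $j(C)$ is transcendental over a field of definition of $(S,g,\iota)$.
\end{enumerate}
Let $\lambda,\lambda'\in H^1(C,\ZZ/5)$ be linearly independent. Then $X(C,\lambda)$ and $X(C,\lambda')$ are deformation equivalent, and they have isomorphic polarized integral Hodge structures and rational Chow motives. They are not derived equivalent, not birational and not $\LL$-equivalent.
\end{theorem}
\begin{proof}
The positive statements follow from the connectedness of $Y_1(5)$, Proposition \ref{isometry} and Lemma \ref{motives}. For the negative ones, apply Proposition \ref{criterion} with $V=T\otimes H^1(C,\Zf)$ and $W=T\otimes\lambda$. By (a), the subspace $W$ is preserved by Hodge endomorphisms. By Proposition \ref{lower}, it lies in $N^1H^3(X(C,\lambda),\ZZ/5)$.

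Suppose that $W$ also lies in $N^1H^3(X(C,\lambda'),\ZZ/5)$. By Proposition \ref{lower} this group then contains $T\otimes\lambda+T\otimes\lambda'=V/5V$, which contradicts Proposition \ref{upper}.
\end{proof}

\begin{remark}\label{generic}
Condition (a) holds at a very general point of any family in which $C$ varies independently of $S$. Indeed, at such a point a Hodge endomorphism commutes with a finite index subgroup of the monodromy group, and hence with $1\otimes\SL_2$.
\end{remark}

\section{Two complete families}\label{families}

It remains to find dihedral K3 surfaces of the two kinds.

\subsection{A double cover of the quintic del Pezzo surface}\label{vinberg}

Let $\Sigma$ be the blowup of $\PP^2$ at the four points $(1:\pm1:\pm1)$. It has automorphism group $\mathfrak S_5$. The union $\Delta$ of its ten lines belongs to $|-2K_\Sigma|$ and has fifteen nodes. Let $\wt\Sigma$ be the blowup of these nodes. The strict transform $\wt\Delta$ is a smooth member of $|-2K_{\wt\Sigma}|$, so the double cover $S\to\wt\Sigma$ branched along $\wt\Delta$ is a K3 surface. It is one of the two surfaces studied by Vinberg \cite{Vin}. Let $\sigma$ be the covering involution.

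Since $\wt\Sigma$ has Picard number $20$, the involution $\sigma$ acts trivially on the N\'eron--Severi lattice and as $-1$ on the transcendental lattice $T_S$, which has rank two. The eigenlattices of an involution of a unimodular lattice are $2$-elementary. So the determinant of $T_S$ is a power of two.

The lifts of $\mathfrak A_5\subset\mathfrak S_5$ to $S$ form a central extension of $\mathfrak A_5$ by $\langle\sigma\rangle$. This group acts on $H^{2,0}(S)$ by a character which is $-1$ on $\sigma$. The square of the character is trivial because $\mathfrak A_5$ is perfect. Its kernel is therefore a copy of $\mathfrak A_5$ acting symplectically.

In this copy, let $\tau$ be the lift of $(x:y:z)\mapsto(x:y:-z)$, which is a double transposition. Let $g$ be an element of order five with $\tau g\tau=g^{-1}$, and put $\iota=\sigma\tau$.

\begin{lemma}\label{firstkind}
The triple $(S,g,\iota)$ is a dihedral K3 surface of the first kind, with $T=T_S$ and $m=2$.
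\end{lemma}
\begin{proof}
The involution $\iota$ is anti-symplectic and inverts $g$. A symplectic involution has eight fixed points \cite{Nik79}, so its trace on $H^2(S)$ is $6$. The invariant subspace of $\langle g,\tau\rangle$ thus has dimension $(22+4\cdot2+5\cdot6)/10=6$, which is also the dimension of $H^2(S)^g$. So $\iota$ acts on $H^2(S)^g$ as $\sigma$ does. Symplectic automorphisms act trivially on $T_S$, and hence $T=T_S$.

The fixed locus of $\iota$ is a disjoint union of smooth curves. The trace of $\iota$ is $4$ on the N\'eron--Severi lattice and $-2$ on $T$, so the fixed locus has Euler characteristic $4$. It maps into the fixed locus of $\tau$ on $\wt\Sigma$, which contains exactly two curves.

The first is the strict transform of the line $z=0$. This line passes through the nodes $(1:0:0)$ and $(0:1:0)$ of $\Delta$, transversally to their branches, and it meets $\Delta$ transversally at $(1:\pm1:0)$. The second is the exceptional curve over the node $(0:0:1)$. Each of the two curves meets $\wt\Delta$ transversally in two points, so its preimage in $S$ is a smooth rational curve. By the Euler characteristic, the fixed locus of $\iota$ consists of both preimages.
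\end{proof}

By Proposition \ref{topology} we obtain a family over $Y_1(5)$ with Hodge numbers $(13,1)$. Since $H^{3,0}(X)=T^{2,0}\otimes H^{1,0}(C)$, the differential of the period map is nowhere zero. The Kodaira--Spencer map is therefore an isomorphism, and the family is locally complete.

The Hodge group of $T$ is a torus. If $C$ has no complex multiplication, the Hodge group of $T\oplus H^1(C)$ therefore contains $1\times\SL_2$, and condition (a) of Theorem \ref{general} holds. The triple $(S,g,\iota)$ is defined over $\overline\QQ$. So Theorem \ref{general} applies whenever $j(C)$ is a transcendental number.

\subsection{Examples over number fields}

We use the following case of \cite[Theorem 1.2]{BE}. Let $Y$ be a smooth projective variety over a $p$-adic field $K$ with good ordinary reduction. Suppose that the special fibre has torsion-free crystalline cohomology and carries a nonzero regular $n$-form. Then $N^1H^n(Y_{\overline K},\ZZ/p)\neq H^n(Y_{\overline K},\ZZ/p)$.

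\begin{proposition}\label{numberfields}
Let $S$ be the surface of Subsection \ref{vinberg}, and let $E$ be the curve $y^2+y=x^3-x$. Let $e\in E$ have order five, and let $(F,\chi)$ be the associated pair. Then the conclusions of Theorem \ref{general} hold for $X(F,\chi)$ and $X(F,\chi')$ whenever $\chi'$ is not a multiple of $\chi$.
\end{proposition}
\begin{proof}
The number $j(E)=110592/37$ is not an integer. So $E$ and $F$ have no complex multiplication, and condition (a) holds. Condition (b) was used only to apply Proposition \ref{upper} to one of the two threefolds. It thus suffices to show that $N^1H^3(X(F,\chi),\ZZ/5)$ is a proper subgroup.

The surface $S$ is the minimal resolution of the double plane
\[
w^2=P,\qquad P=(x^2-y^2)(y^2-z^2)(z^2-x^2).
\]
It is defined over $\QQ$ and has good reduction at $5$. The Hasse invariant of the reduction is the coefficient of $(xyz)^4$ in $P^2$, which is $-6$. So the reduction is ordinary. The curve $E$ has eight points over $\mathbb F_5$, so it too has ordinary reduction.

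The theorem of Bloch and Esnault applies to $S\times E$ with $n=3$. The summand $T^\perp\otimes H^1(E,\ZZ/5)$ lies in $N^1$. Hence
\[
\{\beta\in H^1(E,\ZZ/5)\mid T\otimes\beta\subset N^1H^3(S\times E,\ZZ/5)\}
\]
is a proper subspace of $H^1(E,\ZZ/5)$. It is stable under $\operatorname{Gal}(\overline\QQ/\QQ)$, because $T/5T$ is an eigenspace of $\sigma$. The curve $E$ has seven points over $\mathbb F_3$. So the Frobenius at $3$ has characteristic polynomial $s^2+3s+3$, which is irreducible modulo $5$. The subspace is therefore zero.

Now take $a\in H^1(F,\ZZ/5)$ with nonzero pullback to $E$. For some $t\in T$ the class $\wt t\cup f^*a$ is not in $N^1$ on $S\times E$, and hence it is not in $N^1$ on $X(F,\chi)$.
\end{proof}

\subsection{A family with maximally unipotent monodromy}\label{mum}

We construct surfaces of the second kind from an action of $D$ on the K3 lattice. The lattice orthogonal to the invariants of $g$ is known to be a Hermitian lattice over the fifth cyclotomic ring \cite{GS}. We need a model of it with a particular involution.

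Let $\zeta=e^{2\pi i/5}$, $\varphi=(1+\sqrt5)/2$ and $R=\ZZ[\varphi]$. Let $(Q,b)$ be the root lattice of type $H_4$. It is a free $R$-module of rank four, and $b$ is a totally positive definite symmetric form of determinant $\varphi^{-4}$ for which the roots have square $2$. Let $h$ be the Hermitian extension of $b$ to $\Omega=\ZZ[\zeta]\otimes_RQ$. We give $\Omega$ the even negative definite form
\[
(v,w)=-\Tr_{\QQ(\zeta)/\QQ}\big(c\,h(v,w)\big),\qquad c=\varphi/\sqrt5 .
\]
Fix a root $r\in Q$ with reflection $s_r$. Then $D$ acts on $\Omega$ by
\[
g(x\otimes v)=\zeta x\otimes v,\qquad \iota(x\otimes v)=\bar x\otimes s_r(v).
\]

\begin{lemma}\label{omega}
The lattice $\Omega$ has no vectors of square $-2$. Its discriminant group is $Q/\sqrt5Q\simeq(\ZZ/5)^4$ with the bilinear form $b/5$. On this group $g$ acts trivially and $\iota$ acts as $-s_r$.
\end{lemma}
\begin{proof}
If $h(v,v)=n_0+n_1\varphi$, then $(v,v)=-2(n_0+n_1)$. The totally positive elements of $R$ with $n_0+n_1=1$ are $1$ and $\varphi^{-2}$. So a vector of square $-2$ gives, after rescaling by $\varphi$ if necessary, a vector with $h(v,v)=1$.

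Two such vectors are proportional or orthogonal, by the Cauchy--Schwarz inequality in every complex embedding. The Coxeter group $W(H_4)$ permutes the lines they span, and it acts irreducibly on $Q\otimes_R\CC$. It would thus preserve a decomposition of $\CC^4$ into four lines. This is impossible, since $W(H_4)$ is not solvable.

Put $\delta=\zeta-\bar\zeta$. The different of $\ZZ[\zeta]$ is $(\delta^3)$, we have $(c)=(\delta^{-2})$, and $h$ is unimodular. Hence the dual of $\Omega$ is $\delta^{-1}\Omega$, and $v\mapsto\delta^{-1}\otimes v$ identifies $Q/\sqrt5Q$ with the discriminant group. Since $\delta\bar\delta=\sqrt5\varphi$, the form on this group is
\[
-\tfrac15\Tr_{\QQ(\zeta)/\QQ}b(v,w)\equiv-\tfrac45\,b(v,w)\equiv\tfrac15\,b(v,w)\pmod\ZZ,
\]
where $b(v,w)$ is read in $R/\sqrt5R=\ZZ/5$. The actions of $g$ and $\iota$ follow from $\zeta\equiv1\pmod\delta$ and $\bar\delta=-\delta$.
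\end{proof}

Next consider the even lattice of signature $(3,3)$
\[
L=\begin{pmatrix}-2&3\\3&-2\end{pmatrix}\oplus\begin{pmatrix}2&-3\\-3&2\end{pmatrix}\oplus\begin{pmatrix}0&-5\\-5&0\end{pmatrix}.
\]
Let $g$ act trivially on $L$, and let $\iota$ exchange the two basis vectors of each summand. The invariant and anti-invariant sublattices are
\[
I=\langle2\rangle\oplus\langle-2\rangle\oplus\langle-10\rangle,\qquad T=\langle-10\rangle\oplus\langle10\rangle\oplus\langle10\rangle .
\]

\begin{lemma}\label{secondkind}
There is a smooth family of dihedral K3 surfaces of the second kind over a connected curve $B$, with $m=1$ and with this lattice $T$. The period map identifies $B$ with a Zariski open subset of an arithmetic quotient of the period domain of $T$.
\end{lemma}
\begin{proof}
The discriminant group of $L$ is $(\ZZ/5)^4$. Its bilinear form is $\frac15\langle-2\rangle$ on the $(+1)$-eigenspace of $\iota$, and $\frac15\langle-2,2,2\rangle$ on the $(-1)$-eigenspace. By Lemma \ref{omega}, the corresponding forms for $\Omega$ are $\frac15\langle2\rangle$ and $\frac15b|_{r^\perp}$. The determinant of $b$ is a square modulo $\sqrt5$, so that of $b|_{r^\perp}$ is a non-square. The determinant of $\langle2,-2,-2\rangle$ is also a non-square modulo $5$.

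Nondegenerate forms over $\ZZ/5$ are classified by rank and determinant. So the two discriminant groups are $D$-equivariantly anti-isometric. Gluing $L$ and $\Omega$ gives an even unimodular lattice $\Lambda$ of signature $(3,19)$ with an action of $D$, such that $\Lambda^g=L$.

The lattice $T^\perp\subset\Lambda$ is hyperbolic, and the orthogonal complement of $I$ in it is $\Omega$, which has no $(-2)$-vectors. So there is a class $\kappa\in I$ of positive square which is orthogonal to no $(-2)$-vector of $T^\perp$. The period domain of $T$ has two components, each an upper half-plane. Choose one, and remove the discrete set of periods $\omega$ for which some $(-2)$-vector is orthogonal to both $\omega$ and $\kappa$.

By the surjectivity of the period map, each remaining $\omega$ is the period of a marked K3 surface on which $\kappa$ is ample. The isometries $g$ and $\iota$ fix $\kappa$ and send $\omega$ to $\omega$ and $-\omega$ respectively. By the global Torelli theorem they are induced by unique automorphisms \cite[Chapter 7]{Huy16}.

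We have $\Lambda\otimes\ZZ_2=(L\oplus\Omega)\otimes\ZZ_2$, and $\iota$ exchanges the two summands of $\Omega=\zeta Q\oplus\bar\zeta Q$. So $\Lambda\otimes\ZZ_2$ is a free $\ZZ_2[\iota]$-module. Hence $\Lambda^\iota$ has rank $11$ and discriminant group $(\ZZ/2)^{11}$. For these invariants the fixed locus of $\iota$ is a single smooth rational curve \cite[Theorem 4.2.2]{Nik81}. The surfaces are of the second kind, since $T(1/5)$ has determinant $-8$.

Finally, take a torsion-free subgroup of finite index in $O(T)$ which preserves the chosen component and acts trivially on the discriminant group. Extended by the identity on $T^\perp$, it fixes $\kappa$ and commutes with $D$. By the Torelli theorem the family descends to the quotient $B$.
\end{proof}

By Proposition \ref{topology} we obtain a family of threefolds over $B\times Y_1(5)$ with Hodge numbers $(8,2)$. The derivatives of the line $T^{2,0}\otimes H^{1,0}(C)$ span
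\[
H^{2,1}(X)=\big(T^{1,1}\otimes H^{1,0}(C)\big)\oplus\big(T^{2,0}\otimes H^{0,1}(C)\big),
\]
so this family is locally complete.

The lattice $T$ is isotropic, so $B$ has a cusp. The logarithm $N_1$ of the monodromy there has one Jordan block of size three on $T$. At a cusp of $Y_1(5)$, the logarithm $N_2$ has one block of size two on $H^1(C)$. For $a_1,a_2>0$, the operator $N=a_1N_1\otimes1+a_2\,1\otimes N_2$ satisfies $N^3\neq0$, and its weight filtration has graded pieces of dimensions $1,2,2,1$. The product of the two cusps is thus a point of maximally unipotent monodromy.

\begin{proof}[Proof of Theorem \ref{main}]
Take the families of Subsections \ref{vinberg} and \ref{mum}. Their topology is given by Proposition \ref{topology}. At a very general point of either base, $T$ is the transcendental lattice of $S$ and condition (b) of Theorem \ref{general} holds. Condition (a) holds by Remark \ref{generic}. Choosing one generator $\lambda$ for each of the six lines in $H^1(C,\ZZ/5)$ gives the six threefolds. The pair over a number field is given by Proposition \ref{numberfields}.
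\end{proof}

\begin{remark}
The counterexample persists if $H^3$ is replaced by the whole of topological $K$-theory, with its Hodge structure and Euler form. The odd part is $H^3(X_i,\ZZ)$. The even parts consist of Hodge classes and are identified by parallel transport. Twisted derived categories add nothing, because the Brauer groups of the $X_i$ are trivial.
\end{remark}

\begin{remark}
No Hodge isometry $H^3(X_i,\ZZ)\simeq H^3(X_j,\ZZ)$ with $i\neq j$ is induced by an integral algebraic cycle. Otherwise its inverse would be induced, up to sign, by the transposed cycle, and the invariant $\nu$ would agree on $X_i$ and $X_j$. So the integral Hodge conjecture fails in codimension three on $X_i\times X_j$.
\end{remark}

\begin{remark}
Our examples do not arise from roofs, and they do not contradict \cite[Conjecture 2.6]{KR}. They show that the Hodge isometry of \cite[Proposition 3.4]{KR} cannot be turned into a derived equivalence by a general Torelli theorem, as it can for K3 surfaces. We leave open Question \ref{question} for threefolds of Picard number one. We also leave open the variant of \cite[Section 1.3]{OR} in which the isometry is required to be a parallel transport.
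\end{remark}

\end{document}
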